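# The Optimal Rate of Quantum Interactive Coding over Large Alphabets

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider two-party quantum protocols run over a channel that corrupts an $\varepsilon$ fraction of the transmissions. Leung, Nayak, Shayeghi, Touchette, Yao and Yu simulate any alternating protocol of $n$ messages over an alphabet of size $\mathrm{poly}(n)$ with $n(1+O(\sqrt\varepsilon))$ channel uses. They conjectured that the $\sqrt\varepsilon$ term is optimal. We prove this conjecture. For every message dimension $d\ge \mathrm{poly}(1/\varepsilon)$, we give a protocol whose simulation requires
$$n\,\bigl(1+\Omega(\sqrt\varepsilon)\bigr)$$
channel uses. The bound holds for depolarizing noise, with unlimited shared entanglement, and for every fixed order of speaking. Shorter simulations succeed with probability $e^{-\Omega(\varepsilon n)}$.

## 1 Introduction

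This paper concerns the cost of protecting a quantum conversation from noise. Alice and Bob have a protocol $\Pi$ in which they pass a $d$-dimensional register (a *qudit*) back and forth $n$ times. Their channel is noisy, so they run a longer protocol $\Pi'$, with $T$ transmissions, that should reproduce the output of $\Pi$ on every input state. Three quantities describe such a simulation:

- The **noise rate** $\varepsilon$. The *depolarizing channel* replaces each qudit independently, with probability $\varepsilon$, by the maximally mixed state. An *adversarial channel* may tamper with an $\varepsilon$ fraction of the transmissions.
- The **rate** $n/T$, which should tend to $1$ as $\varepsilon\to0$.
- The **success probability**, which should tend to $1$ as $n\to\infty$.

For one-way communication with large $d$, the best rate is $1-\Theta(\varepsilon)$. Interaction appears to cost more, because an unnoticed error also spoils the messages that follow it.

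**The square-root conjecture.** Leung, Nayak, Shayeghi, Touchette, Yao and Yu [LNSTYY21, Theorem 1.1] achieved rate $1-O(\sqrt\varepsilon)$, with failure probability $2^{-\Theta(\varepsilon n)}$, against adversarial noise over alphabets of size $\mathrm{poly}(n)$. They conjectured that this is optimal up to the constant in front of $\sqrt\varepsilon$. To our knowledge, the only converse known in their setting is the one inherited from one-way communication. Table 1 summarizes the situation.

| Reference | Messages | Noiseless protocol | Bound on the rate |
|---|---|---|---|
| [KR13] | bits | not alternating | $\le 1-\Omega(\sqrt{\varepsilon\log(1/\varepsilon)})$ |
| [Hae14] | bits | alternating | $\ge 1-O(\sqrt\varepsilon)$ |
| [BNTTU14] | qubits | alternating | $\ge\Omega(1)$ |
| [LNSTYY21] | large qudits | alternating | $\ge 1-O(\sqrt\varepsilon)$ |
| One-way converse | large qudits | alternating | $\le 1-\Omega(\varepsilon)$ |
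| **This paper** | large qudits | alternating | $\le 1-\Omega(\sqrt\varepsilon)$ |

*Table 1: Rates under random noise, for simulations with a fixed order of speaking.*

**Our result.** We prove the conjecture.

**Theorem 1.** *There are absolute constants $c,C>0$ with the following property. Let $0<\varepsilon\le c$ and $d\ge\varepsilon^{-C}$, and let $n\ge C\varepsilon^{-2}$ be even. There is an alternating protocol $\Pi$ with $n$ qudit messages such that every simulation using the depolarizing channel at most $(1+c\sqrt\varepsilon)n$ times succeeds, on some input, with probability at most $e^{-c\varepsilon n}$.*

*This holds even if the simulation has free shared entanglement and an arbitrary fixed order of speaking. It also holds for adversarial noise.*

For fixed $\varepsilon$, an alphabet of size $n^{\Omega(1)}$ satisfies the hypothesis once $n$ is large. The optimal rate in the setting of [LNSTYY21] is therefore $1-\Theta(\sqrt\varepsilon)$. The exponent $\varepsilon n$ is also optimal, since running $\Pi$ with no coding succeeds with probability at least $(1-\varepsilon)^n$ under depolarizing noise.

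**Remark (scope).** The conference paper [LNSTYY18] states the rate $1-O(\sqrt\varepsilon)$, and the conjecture, for arbitrary $d$. Theorem 1 shows that no better bound holds uniformly in $d$. It does not cover a fixed dimension, such as $d=2$, as $\varepsilon\to0$.

**Related work.** Interactive coding began with Schulman [Sch92, Sch96]. Kol and Raz [KR13] proved the first square-root converse, for a classical protocol that is not alternating. Efremenko, Kol, Paramonov and Saxena [EKPS23] showed that allowing arbitrary speaking orders in the noiseless protocol can keep the rate bounded away from $1$.

For alternating classical protocols, Haeupler [Hae14] achieved rate $1-O(\sqrt\varepsilon)$ under random noise. He conjectured that this is optimal, and gave the heuristic that we recall in Section 2.1. Our Theorem 2 includes the large-alphabet, fixed-order case of that converse. With erasures or feedback, better rates are possible [GH15].

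Brassard, Nayak, Tapp, Touchette and Unger [BNTTU14] gave the first constant-rate quantum scheme. Our proof adapts two tools from quantum communication complexity: the guessing bound of Nayak and Salzman [NS02], and round elimination by Uhlmann's theorem, as in Klauck, Nayak, Ta-Shma and Zuckerman [KNTZ07]. We also use the analysis of the pretty good measurement by Barnum and Knill [BK02].

## 2 Technical Overview

This section is informal. The proof does not rely on it.

### 2.1 Where the Square Root Comes From

Our hard task is pointer chasing on a tree of arity $q=d^2$. Superdense coding advances one level per qudit, so the noiseless protocol uses the whole entanglement-assisted capacity of the channel.

Haeupler's heuristic runs as follows. Checking for errors once every $k$ rounds wastes a $1/k$ fraction of the rounds. Each error then wastes about $k$ rounds in the wrong subtree. The total loss $1/k+\varepsilon k$ is $\Omega(\sqrt\varepsilon)$.

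### 2.2 Challenges in Proving It for Quantum Protocols

**Challenge 1: Progress is in superposition.** A simulation need not be at any definite level of the tree. We split its state into components according to their *lag*, the number of levels by which they trail the noiseless protocol. Lag cannot decrease. If it stays $o(\sqrt N)$ for $N$ rounds, then in a typical window of $\sqrt N$ rounds almost all components advance one level per round.

**Challenge 2: Weak checks can add up.** In a quantum protocol, $k$ deviations of amplitude $\gamma$ can have total effect $k\gamma$ at a cost of only about $k\gamma^2$. This happens in interaction-free measurement [KWHZK95] and in low-information protocols for AND [JRS03]. A round-by-round hybrid argument is therefore too weak. We treat a whole window with one operator inequality. It shows that a component moving at full speed does not notice errors.

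**Challenge 3: Components can interfere.** Each component might miss an error while their superposition detects it. We rule this out using the error itself. An error makes the parties leave the true path, and components with different lags leave it at different levels. No component has enough communication to learn the wrong branch taken by another, so the interference terms are negligible.

**Challenge 4: The protocol can be arbitrarily long.** The argument above needs $q\ge\mathrm{poly}(N)$, so we apply it to blocks of $N\approx1/\varepsilon$ rounds. We join the blocks with a potential function. It measures the cheapest way to write the state as a sum of vectors that have not yet leaked anything about the remaining subtree.

### 2.3 Structure of the Proof

Section 3 sets up the model and a measure of leaked information. Section 4 reduces Theorem 1 to pointer chasing. Section 5 states the main technical lemma (Lemma 7), which says that one error costs $\Omega(\sqrt N)$ rounds, and derives the theorem from it. Section 6 proves that lemma.

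### 2.4 Open Problems

The main remaining case is constant $d$. We use the large alphabet to make round elimination almost exact within a single level. We also leave open adaptive speaking orders, and whether the bound holds for a noiseless protocol with unentangled inputs.

## 3 Definitions and Preliminaries

All spaces are finite-dimensional. We write $\langle G\rangle_\theta=\langle\theta,G\theta\rangle$ and omit tensor products with the identity. For standard facts about entropy and fidelity, see [Wat18].

### 3.1 Quantum protocols

We follow [LNSTYY21]. In a noiseless protocol, the parties take turns applying a unitary to their private register and the message qudit. The input is an arbitrary joint state, possibly entangled.

A simulation may use arbitrary local operations, and we also allow it any shared state that is independent of the input. The direction of each transmission is fixed in advance. Our hard protocol leaves Bob with a classical string. We count a simulation as successful whenever Bob obtains that string.

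### 3.2 Pointer chasing

Let $\Sigma$ be an abelian group of order $q$. The nodes at *level* $h$ are the strings in $\Sigma^h$, for $0\le h\le n$. We write $w\succeq u$ if $u$ is a prefix of $w$. Levels larger than $n$ are read as $n$.

Each internal node has a label in $\Sigma$. Alice *owns* the even levels and holds their labels, and Bob owns the odd levels. Following the labels from the root gives the *true path* $\pi\in\Sigma^n$. Let $X_u$ and $Y_u$ be the sets of Alice's and Bob's internal nodes in the subtree rooted at $u$.

Each party keeps its labels in a register. A local operator is *legal* if it commutes with the standard-basis measurement of that register. Let $C_u^A$ project onto the event that Alice's labels at the proper ancestors of $u$ all point towards $u$. Define $C_u^B$ likewise, and put $C_u=C_u^AC_u^B$. At each level the projectors $C_u$ are orthogonal and sum to $I$.

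In a *symbol protocol*, each round has a predetermined speaker. The speaker applies legal operators $(K_c)_{c\in\Sigma}$ with $\sum_cK_c^\dagger K_c=I$ and sends $c$. With error $e\in\Sigma$, a round of Alice and a round of Bob are, respectively, the isometries
$$\sum_c|c\rangle_A|c+e\rangle_B\otimes K_c,\qquad\qquad \sum_c|c-e\rangle_A|c\rangle_B\otimes K_c .$$
The new registers form the parties' *views*, and later operators may be controlled on them. We write $\mathcal U$ for a product of rounds, and $\mathcal U_e$ to display the errors. Every round commutes with every $C_u$. Under *$\varepsilon$-noise*, each error is independently uniform in $\Sigma$ with probability $\varepsilon$, and zero otherwise.

We place the labels in uniform superposition. Since all operators are legal, this is equivalent to choosing them uniformly at random. We will also apply rounds to vectors that are unnormalized or never occur in a real execution.

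The range of $C_u$ is a tensor product of local spaces and is preserved by the protocol. It is thus an instance of the same model on the subtree at $u$, with the other labels treated as workspace. Every statement below also holds with the parties exchanged.

### 3.3 Leak and freshness

Let $V$ be a set of Alice's nodes. For $z\in\Sigma^V$, let $\theta[z]$ be Bob's reduced operator after the labels on $V$ in $\theta$ are projected onto $z$.

**Definition (leak).** Put
$$\Lambda(\theta;V)=\min\bigl\{\operatorname{Tr}\sigma:\ \theta[z]\le q^{-|V|}\sigma\text{ for all }z\bigr\}.$$
*Alice's leak at level $h$* is $\Lambda_h^A(\theta)=\sum_{u\in\Sigma^h}\Lambda(C_u\theta;X_u)$. Bob's leak $\Lambda^B_h$ is defined symmetrically.

Parts (b) and (c) of the next lemma are a form of the Nayak–Salzman bound. For an operator controlled by labels, $\mathbb E$ denotes the average over uniform labels.

**Lemma 3.**

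(a) *$\Lambda(\theta;V)\ge\|\theta\|^2$, with equality for $V=\emptyset$. Both $\sqrt{\Lambda(\cdot\,;V)}$ and $\sqrt{\Lambda_h^A}$ are norms.*

(b) *Let $V_i\subseteq V$, and let $R_i$ be an operator on Bob's side controlled by the labels on $V\setminus V_i$. Then*
$$\sum_i\Lambda(R_i\theta;V_i)\le\Lambda(\theta;V)\,\Bigl\|\sum_i\mathbb E\,R_i^\dagger R_i\Bigr\|.$$

(c) *Legal contractions of Alice, contractions of Bob, and rounds of Bob do not increase $\Lambda(\cdot\,;V)$. A round of Alice multiplies it by at most $q$.*

(d) *$\Lambda_h^A(\theta)$ is nonincreasing in $h$.*

*Proof.* (a) Sum the defining inequalities over $z$ and take traces. For the triangle inequality, optimize $s>0$ in
$$(\theta+\xi)(\theta+\xi)^\dagger\le(1+s)\theta\theta^\dagger+(1+1/s)\xi\xi^\dagger.$$

(b) If $\sigma$ is feasible for $(\theta,V)$, then $\mathbb E\,R_i\sigma R_i^\dagger$ is feasible for $(R_i\theta,V_i)$.

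(c) A legal contraction $K$ of Alice satisfies $(K\theta)[z]\le\theta[z]$. Bob's operations apply a trace-nonincreasing positive map that does not depend on $z$. After a round of Alice, $I_q\otimes\sigma$ is feasible.

(d) Apply (b) to $C_u\theta$ with the operators $C_w$, where $w$ ranges over the children of $u$. ∎

**Definition (freshness).** A *fresh projector* of Alice at $u$ is a projector $F\le C_u^A$ on her side such that $FgF=(\mathbb Eg)F$ for every function $g$ of the labels on $X_u$. A vector $\theta$ is *$h$-fresh* if $\Lambda_h^A(\theta)=\Lambda_h^B(\theta)=\|\theta\|^2$. Put
$$f_h(\theta)=\max\{|\langle\xi,\theta\rangle|:\ \xi\text{ is $h$-fresh},\ \|\xi\|\le1\}.$$

For $\theta$ in the range of $C_u$, we have $\Lambda(\theta;X_u)=\|\theta\|^2$ exactly when $\theta[z]$ does not depend on $z$. By the Schmidt decomposition, this holds exactly when some fresh projector fixes $\theta$: take the support of Alice's reduced operator. Hence $\theta$ is $h$-fresh if and only if it is fixed by $\sum_{u\in\Sigma^h}F_u^A\otimes F_u^B$ for some fresh projectors.

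Every vector is $n$-fresh, and an $h$-fresh vector is fresh at all larger levels. The initial state of a protocol is $0$-fresh. Finally, $f_h(\theta)^2=\sum_{u\in\Sigma^j}f_h(C_u\theta)^2$ whenever $j\le h$.

## 4 The Hard Protocol

Take $\Sigma=\mathbb Z_d^2$, so $q=d^2$. The input of $\Pi$ consists of classical labels and $n$ maximally entangled pairs of qudits.

Before round $i$, the sender knows the first $i-1$ symbols of $\pi$. The sender looks up $\pi_i$, records it, and transmits it by superdense coding with the $i$-th pair. The receiver decodes it by a unitary. After $n$ rounds, Bob holds $\pi$.

Consider a simulation of $\Pi$, and implement each of its transmissions by teleportation. A uniform error in the teleportation message applies a uniform generalized Pauli operator, which fully depolarizes the qudit. The simulation thus becomes a symbol protocol of the same length under $\varepsilon$-noise. Its operators can be made legal by letting it work on a copy of the labels. So it suffices to prove the following.

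**Theorem 2.** *There are absolute constants $c,C>0$ such that the following holds whenever $0<\varepsilon\le c$, $q\ge\varepsilon^{-C}$ and $n\ge\varepsilon^{-2}$. Consider any symbol protocol with shared entanglement and at most $(1+c\sqrt\varepsilon)n$ rounds. For uniform labels and $\varepsilon$-noise, Bob outputs $\pi$ with probability at most $e^{-c\varepsilon n}$.*

## 5 Analysis

From now on, $N\ge C_0$ and $q\ge N^{C_0}$, where $C_0$ is a sufficiently large absolute constant. We put $Z=11N\ln q$.

### 5.1 Useful Lemmas

A party that has leaked little can have disturbed only a few subtrees.

**Lemma 4.** *Let $\theta\ne0$ lie in the range of $C_u$, and let $h\ge|u|$. Alice has fresh projectors $F_w$ at the level-$h$ nodes $w\succeq u$ such that*
$$\sum_w\|(C_w^A-F_w)\theta\|^2\ \le\ 2\|\theta\|^2\ln\frac{\Lambda(\theta;X_u)}{\|\theta\|^2}\ \le\ 2\bigl(\Lambda(\theta;X_u)-\|\theta\|^2\bigr).$$

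*Proof.* The second inequality is $\ln x\le x-1$. For the first, normalize $\theta$ and measure the labels on $X_u$. For a set $V$ of nodes, let $\mathrm{def}(V|\cdot)=|V|\ln q-H(\text{labels on }V\,|\cdot)\ge0$. Operator monotonicity of the logarithm gives $\mathrm{def}(X_u|B)\le\ln\Lambda(\theta;X_u)$, where $B$ is Bob's system.

Let $V_0$ consist of the nodes of $X_u$ at levels less than $h$. The chain rule and strong subadditivity give
$$\sum_w\mathrm{def}(X_w|V_0B)\le\mathrm{def}(X_u|B).$$
The event $C_w^A$ is determined by the labels on $V_0$. So the $w$-th term is at least $\|C_w^A\theta\|^2\delta_w$, where $\delta_w$ is the value of $\mathrm{def}(X_w|B)$ in the normalization of $C_w^A\theta$.

Write that unit vector as $q^{-|X_w|/2}\sum_z|z\rangle\theta_z$. Let $\rho_z$ be Bob's reduced operator of $\theta_z$, and let $\bar\rho=\mathbb E\rho_z$. Klein's inequality, applied to $a\ln(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$, gives
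$$\delta_w=\mathbb E_z\operatorname{Tr}\rho_z(\ln\rho_z-\ln\bar\rho)\ge\mathbb E_z\|\sqrt{\rho_z}-\sqrt{\bar\rho}\|_2^2\ge\tfrac12\mathbb E_{z,z'}\|\sqrt{\rho_z}-\sqrt{\rho_{z'}}\|_2^2 .$$
Fix the best $z'$. By Uhlmann's theorem there are unitaries $U_z$, on the remaining tensor factor of the range of $C^A_w$, with $\mathbb E_z\|\theta_z-U_z\theta_{z'}\|^2\le2\delta_w$. Let $F_w$ project onto the range of the isometry $q^{-|X_w|/2}\sum_z|z\rangle\otimes U_z$. This projector is fresh, and $\|(C_w^A-F_w)\theta\|^2\le2\|C_w^A\theta\|^2\delta_w$. ∎

If Bob cannot guess where the path goes, then he has leaked almost nothing about the subtree it reaches.

**Lemma 5 (round elimination).** *Let $\|\theta\|\le1$ and $\Lambda_h^B(\theta)\le q^{5N}$. Suppose Alice owns $a$ of the levels $h,\dots,h'-1$. Then Bob has fresh projectors $F_w$ at level $h'$ such that $\theta'=\sum_wC_w^AF_w\theta$ satisfies*
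$$\|\theta-\theta'\|\le2\bigl(Z\,\Lambda_h^A(\theta)\,q^{-a}\bigr)^{1/4},\qquad\Lambda_{h'}^B(\theta')=\|\theta'\|^2,\qquad\Lambda_{h'}^A(\theta')\le\Lambda_h^A(\theta).$$

*Proof.* Apply Lemma 4, for Bob, to each $\theta_u=C_u\theta$ with $u\in\Sigma^h$. Put $L_w=C_w^B-F_w$. The log-sum inequality gives $\sum_u\sum_{w\succeq u}\|L_w\theta_u\|^2\le Z$.

Let $P_u$ be the spectral projector of $\sum_{w\succeq u}L_w$ for the interval $[0,\mu]$. Markov's inequality and Lemma 3(b) give, respectively,
$$\sum_u\|(I-P_u)\theta_u\|^2\le Z/\mu,\qquad\sum_u\sum_{w\succeq u}\|C_w^AL_wP_u\theta_u\|^2\le\Lambda_h^A(\theta)\,\mu\, q^{-a}.$$
Now $\theta-\theta'=\sum_u\sum_{w\succeq u}C_w^AL_w\theta_u$, and the projectors $C_w^AL_w$ are orthogonal. So $\|\theta-\theta'\|$ is at most the sum of the square roots of these two bounds. Optimize over $\mu$. The other two assertions follow from freshness and Lemma 3. ∎

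**Corollary 6.** *Let $\|\theta\|\le1$. Suppose both leaks of $\theta$ at level $h$ are at most $q^{5N}$, and one of them is at most $q^m$, for an integer $m\ge0$. Then for each integer $i\ge1$ there is an $(h+2m+4i)$-fresh vector $\theta'$ with $\|\theta'\|\le\|\theta\|$ and $\|\theta-\theta'\|\le q^{-i/8}$.*

*Proof.* If $h+2m+4i\ge n$, take $\theta'=\theta$. Otherwise, say $\Lambda_h^A(\theta)\le q^m$. Apply Lemma 5 across $2m+2i$ levels, and then, with the parties exchanged, across $2i$ more levels. The second step preserves Bob's freshness, since on each range of $C_w$ it acts only on Alice's side. The total error is at most $4(Zq^{-i})^{1/4}\le q^{-i/8}$. ∎

### 5.2 Main Technical Lemma

Let $\nu$ be the following distribution on errors for $N$ rounds. With probability $1/2$ all errors are zero. Otherwise one uniformly chosen round receives a uniform error.

**Lemma 7 (main technical lemma).** *There are absolute constants $\beta\in(0,1)$ and $C_0$ such that the following holds. Let $N\ge C_0$, $q\ge N^{C_0}$ and $\Delta=\lceil\beta\sqrt N\rceil$, and let the tree have depth at least $2N$. For every $N$-round symbol protocol and every $0$-fresh unit vector $\psi$,*
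$$\mathbb E_{e\sim\nu}\,f_{N-\Delta}(\mathcal U_e\psi)^2\ge\beta .$$

That is, a constant part of the state falls $\Delta$ levels behind. The proof is in Section 6.

### 5.3 Potential Function Analysis

Set $N=\lfloor1/\varepsilon\rfloor$, $\lambda=\ln(16/\beta)/\Delta$ and $i_0=\lceil\sqrt{N/\ln N}\rceil$. In this subsection, $o(1)$ refers to $N\to\infty$ and is uniform in everything else. Note that $\lambda=\Theta(N^{-1/2})$ and $\lambda i_0=o(1)$.

Give level $h$ the weight $\omega(h)=e^{\lambda\min\{h,\,n-2N\}}$, and define the potential
$$\Phi(\theta)=\inf\Bigl\{\sum_j\omega(h_j)\|\xi_j\|:\ \theta=\sum_j\xi_j,\ \text{each $\xi_j$ is $h_j$-fresh}\Bigr\}.$$
This is a norm. The number of blocks is unbounded, so we cannot discard approximation errors. The next lemma bounds their potential.

**Lemma 8.** *If $\|\theta\|\le3q^{-i_0/8}$ and both leaks of $\theta$ at level $h$ are at most $q^{N+1}$, then $\Phi(\theta)=o(1)\,e^{\lambda h}$.*

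*Proof.* Put $\theta_0=\theta$, $h_0=h$ and $h_j=h_{j-1}+2(N+2)+4\cdot2^ji_0$. Apply Corollary 6 to $\theta_{j-1}$ to get an $h_j$-fresh vector $\xi_j$, and let $\theta_j=\theta_{j-1}-\xi_j$. Then $\|\xi_j\|\le\|\theta_{j-1}\|$ and $\|\theta_j\|\le q^{-2^ji_0/8}$.

Step $j$ increases the square root of each leak by at most $\|\xi_j\|$. So the leaks of $\theta_j$ at level $h_j$ stay below $q^{N+2}$, as the next step requires. The process ends when $h_j\ge n$.

Since $h_j-h=O(2^jN)$ and $i_0\ln q\ge\sqrt{N\ln N}$,
$$\Phi(\theta)\le3e^{\lambda h}\sum_{j\ge1}\exp\Bigl(2^j\bigl(O(\sqrt N)-\tfrac1{16}\sqrt{N\ln N}\bigr)\Bigr)=o(1)\,e^{\lambda h}.\qquad∎$$

**Lemma 9 (potential change per block).** *For any $N$ rounds under $\varepsilon$-noise, and any vector $\theta$,*
$$\mathbb E\,\Phi(\mathcal U_e\theta)\le e^{\lambda N}(1-\beta/8)\,\Phi(\theta).$$

*Proof.* By linearity, it suffices to prove the bound $e^{\lambda N}(1-\beta/8)\,\omega(h)$ for an $h$-fresh unit vector $\theta$. If $h>n-2N$, this is immediate, because $\mathcal U_e\theta$ is $n$-fresh and $\omega(n)=\omega(h)$.

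Let $h\le n-2N$. Write $\psi=\mathcal U_e\theta$ and $f=f_{h+N-\Delta}(\psi)$. The probabilities that no round is randomized, and that exactly one is, are both at least $1/4$. So the noise distribution dominates $\nu/2$. Applying Lemma 7 at every node of level $h$ gives $\mathbb Ef^2\ge\beta/2$.

Choose an $(h+N-\Delta)$-fresh vector $\xi$ with $\|\xi\|=f$ and $\|\psi-\xi\|=\sqrt{1-f^2}$. One party speaks at most $\lfloor N/2\rfloor$ times. Hence Corollary 6 gives an $(h+N+4i_0)$-fresh vector $\psi'$ within $q^{-i_0/8}$ of $\psi$.

At that level, both leaks of $(\psi'-\xi)/2$ are at most $1$. A second use of Corollary 6 gives an $(h+N+8i_0)$-fresh vector $\xi'$ within $2q^{-i_0/8}$ of $\psi'-\xi$. Lemma 8 applies to the remainder $\psi-\xi-\xi'$ at level $h+N+8i_0$. Therefore
$$\Phi(\psi)\le e^{\lambda(h+N)}\bigl(e^{-\lambda\Delta}+\sqrt{1-f^2}+o(1)\bigr).$$
The expression in parentheses has mean at most $\beta/16+1-\beta/4+o(1)\le1-\beta/8$. ∎

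### 5.4 Proof of Theorems 1 and 2

*Proof of Theorem 2.* Pad the protocol to $b=\lceil(1+c\sqrt\varepsilon)n/N\rceil$ blocks of $N$ rounds. The initial state has potential at most $1$. By Lemma 9, the final state $\psi$ satisfies $\mathbb E\,\Phi(\psi)\le e^{\lambda bN-\beta b/8}$.

Let $(D_w)_{w\in\Sigma^n}$ be Bob's legal output measurement. Success corresponds to $Q=\sum_wC_wD_w$, which commutes with every $C_u$. For an $h$-fresh vector $\xi$, Lemma 3(b) gives
$$\|\sqrt Q\,\xi\|\le q^{-\lfloor(n-h)/2\rfloor/2}\|\xi\|\le e^{-\lambda(n-2N)}\omega(h)\|\xi\|.$$
Thus $\langle Q\rangle_\psi\le\|\sqrt Q\psi\|\le e^{-\lambda(n-2N)}\Phi(\psi)$. Since $b\ge\varepsilon n$, the success probability is at most
$$\exp\bigl(\lambda(c\sqrt\varepsilon\,n+3N)-\beta\varepsilon n/8\bigr).$$
We have $\lambda=O(\sqrt\varepsilon)$ and $N\le\varepsilon n$. For small enough $c$, the bound is at most $e^{-c\varepsilon n}$. ∎

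*Proof of Theorem 1.* The depolarizing case follows from Section 4 and Theorem 2.

An adversary can imitate depolarizing noise of rate $\varepsilon/2$. By a Chernoff bound, this exceeds its budget with probability $e^{-\Omega(\varepsilon T)}$, which suffices when $T\ge n/4$. When $T<n/4$, Lemma 3 bounds the success probability by $q^{-n/4}$ even without noise. Adjusting $c$ and $C$ completes the proof. ∎

## 6 Proof of the Main Technical Lemma

Suppose Lemma 7 is false. Then there is a sequence of counterexamples along which
$$N\to\infty,\qquad\frac{\log q}{\log N}\to\infty,\qquad\Delta=o(\sqrt N),\qquad\mathbb E_{e\sim\nu}f_{N-\Delta}(\mathcal U_e\psi)^2=o(1).\tag{1}$$
All asymptotics now refer to this sequence. Fix an even integer $k=(1+o(1))\sqrt N$. All levels that we use are below $2N$.

We keep track of two sizes of error.

- A quantity is *negligible* if it is at most $N^{O(1)}q^{-\Omega(1)}$. We write $\theta\doteq\xi$ if $\|\theta-\xi\|$ is negligible, and $\theta\perp\xi$ if $|\langle\theta,\xi\rangle|$ is negligible. Polynomially many such errors may be added.
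- We write $\theta\approx\xi$ if $\|\theta-\xi\|=o(1)$. For indexed families, $\theta_u\approx\xi_u$ means $\sum_u\|\theta_u-\xi_u\|^2=o(1)$. This does not by itself imply $\sum_u\theta_u\approx\sum_u\xi_u$.

In each lemma, the $o(1)$ in the conclusion depends only on $N$, $q$ and the $o(1)$ in the hypothesis. Results stated for vectors of norm at most $1$ extend to norm $O(1)$ by scaling.

### 6.1 A Speed Limit

Call $\theta$ *$h$-slow* if, at level $h$, the owner's leak is at most $1$ and the other leak is at most $q^{N+1}$. Slow vectors have norm at most $1$, and $h$-fresh vectors of norm at most $1$ are $h$-slow. Put
$$s_h(\theta)=\max\{|\langle\xi,\theta\rangle|:\xi\text{ is $h$-slow}\}.$$
Call $\theta$ *$h$-admissible* if $\|\theta\|\le1$ and the same two leaks are at most $q^{1/2}$ and $q^{3N}$, respectively.

**Lemma 10.** *Let $\theta$ be $h$-admissible, and let $\mathcal U$ consist of $r\le N$ rounds with arbitrary errors. For each $h'\ge h+\max\{r,1\}$, there is an $h'$-slow $\xi$ with $\mathcal U\theta\doteq\xi$.*

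*If $r\ge2$ and, for some $i$, the speaker of the $i$-th round does not own level $h+i-1$, then the same holds for $h'=h+r-1$.*

*Proof.* Maintain a current level $j$, initially $h$, at which the owner's leak is at most $q^{1/2}$. Rounds of the other party preserve this, and the other leak never exceeds $q^{4N}$.

Just before a round of the owner, apply Lemma 5 across one level and increase $j$ by one. This changes the vector negligibly. The new owner's leak is at most $1$. The other leak is at most $q^{1/2}$, and it stays below $q^{N+1}$ until the next increase.

At the end $j\le h+r$, with equality only if the $i$-th speaker owns level $h+i-1$ for every $i$. Apply Lemma 5 further until $j=h'$. ∎

### 6.2 Decoding at Full Speed

A *decoder* of Alice for level $h$ in a unit vector $\theta$ is a family $(D_u)_{u\in\Sigma^h}$ of operators on her side such that
$$0\le D_u\le C_u^A,\qquad\sum_uD_u\le I,\qquad\sum_u\langle D_uC_u^B\rangle_\theta=1-o(1).$$
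Expanding the squares shows that $D_u\theta\approx\sqrt{D_u}\theta\approx C_u\theta$. Summing over descendants gives decoders for smaller levels.

Suppose Bob can list a few candidates for the next node. Then Alice must know the current node, because one symbol cannot carry the labels of two nodes. The next lemma makes this precise.

**Lemma 11.** *Suppose Alice owns level $h$, and owns $a$ of the levels $0,\dots,h$. Let $\theta$ be a unit vector with $\Lambda_0^A(\theta)\le q^{a+1/2}$. Suppose Bob has operators $0\le L_w\le C_w^B$, for $w\in\Sigma^{h+1}$, with*
$$\sum_w\langle L_w\rangle_\theta\le Z,\qquad\sum_w\langle C_w^AL_w\rangle_\theta=1-o(1).$$
*Then Alice has a decoder for level $h$ in $\theta$.*

*Proof.* Let $\mu=q^{1/8}$. For $u\in\Sigma^h$, define
$$Q_u=\sum_{x\in\Sigma}C_{ux}^AL_{ux},\qquad P_u=C_u^B\,\mathbf 1\Bigl[\sum_xL_{ux}\le\mu\Bigr],\qquad P=\mathbf 1\Bigl[\sum_wL_w\le\mu\Bigr].$$
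Note that $0\le Q_u\le C_u$. The positive contractions $\sum_uC_u^AP_u$, $\sum_uQ_u$ and $P$ all have expectation $1-o(1)$ in $\theta$. Hence the vectors $\theta_u=P_uQ_uP\theta$ satisfy $\sum_u\theta_u\approx\theta$. Each $\theta_u$ lies in the range of $C_u$.

Let $z$ denote Alice's labels at levels less than $h$. Let $\rho_{z,u}$ be her reduced operator of $\theta_u$ after projecting onto $z$. For $S\subseteq\Sigma^h$, put $\rho_{z,S}=\sum_{u\in S}\rho_{z,u}$. We claim that
$$\sum_z\bigl\|\sqrt{\rho_{z,S}}\sqrt{\rho_{z,S^c}}\bigr\|_1\le q^{-1/8}.\tag{2}$$

Give Bob an extra register holding $u$. By Uhlmann's theorem, the left side of (2) equals
$$\Bigl\langle\sum_{u\in S}|u\rangle\theta_u,\ U\sum_{u\notin S}|u\rangle\theta_u\Bigr\rangle$$
for a unitary $U$ of Bob controlled by $z$. Define
$$J=\sum_{u\in S}|u\rangle\langle u|\otimes\sqrt{Q_u}P_u,\qquad J'=\sum_{u\notin S}|u\rangle\otimes P_uQ_u .$$
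The first vector in the inner product is $J^\dagger$ applied to $\sum_{u\in S}|u\rangle\sqrt{Q_u}P\theta$, which has norm at most $1$. So the inner product is at most $\|JUJ'P\theta\|$.

We bound this by Lemma 3(b). First average over the labels at the nodes of $S$. Only $J$ depends on them, and the average of $J^\dagger J$ is at most $\mu/q$. Next,
$$\mathbb E\,PJ'^\dagger J'P\le q^{-a}P\Bigl(\sum_wL_w\Bigr)P\le\mu q^{-a}.$$
Therefore $\|JUJ'P\theta\|^2\le q^{a+1/2}\cdot(\mu/q)\cdot\mu q^{-a}=q^{-1/4}$, which proves (2).

Alice reads $z$ and applies the pretty good measurement $D_{z,u}=\rho_z^{-1/2}\rho_{z,u}\rho_z^{-1/2}$, where $\rho_z=\sum_u\rho_{z,u}$ and the inverse is taken on the support. Then $D_u=\sum_zD_{z,u}$ satisfies $D_u\le C_u^A$.

Grouping the outcomes into $S$ and $S^c$ gives the pretty good measurement for two states. Its error is at most twice the optimal error [BK02], and the optimal error is at most the left side of (2). A uniformly random $S$ separates any two nodes with probability $1/2$. So the total error on $\sum_u\theta_u$ is at most $4q^{-1/8}$. ∎

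**Definition (full speed).** Suppose Alice owns the root. Let $\phi$ be a $0$-admissible unit vector, followed by $R$ alternating rounds that start with Alice, where $2k+4\le R\le3k$. Let $\phi_r$ be the state after $r$ error-free rounds. We say $\phi$ *runs at full speed* if $s_{R-1}(\phi_R)=o(1)$.

By Lemma 10, it follows that $s_{r-1}(\phi_r)=o(1)$ for all $1\le r\le R$.

**Lemma 12.** *Suppose $\phi$ runs at full speed.*

(a) *For even $h\le R-2$, Alice has decoders for level $h$ in both $\phi_h$ and $\phi_{h+1}$. If $\phi$ is $0$-fresh, the same holds for Bob and odd $h$.*

(b) *There is a $2$-fresh vector $\xi$ with $\phi_2\approx\xi$.*

*Proof.* (a) Apply Lemma 4, for Bob, to $\phi_{h+2}$ at level $h+1$. It gives fresh projectors $F_w$ with $\sum_w\langle C_w^B-F_w\rangle_{\phi_{h+2}}\le Z$. The projection $\sum_wC_w^AF_w\phi_{h+2}$ is $(h+1)$-slow, so its squared norm is at most $s_{h+1}(\phi_{h+2})=o(1)$.

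Round $h+2$ is Bob's. Conjugating $C_w^B-F_w$ by its isometry gives operators $L_w$ on Bob's side at time $h+1$. They satisfy the hypotheses of Lemma 11 for $\phi_{h+1}$, so Alice has a decoder there. Conjugating that decoder by her own round $h+1$ gives one in $\phi_h$. If $\phi$ is $0$-fresh, Bob's leak also satisfies the hypothesis of Lemma 11, and the argument is symmetric.

(b) By Lemma 5, $\phi\doteq\phi'$ with $\Lambda_1^B(\phi')\le1$. After two rounds, $\Lambda_1^B(\phi'_2)\le q$. Let $(D_w)$ be Alice's decoder for level $2$ in $\phi_2$, and put $\zeta=\sum_w\sqrt{D_w}C_w\phi'_2$. Then $\zeta\approx\phi_2$, and Lemma 3(b) gives $\Lambda_2^B(\zeta)\le q\cdot q^{-1}=1$.

Apply the last bound of Lemma 4 to each $C_w\zeta$, with $h=2$. This gives fresh projectors with $\sum_wC_w^AF_w^B\phi_2\approx\phi_2$. By Lemma 10, $\phi_2$ is also negligibly close to a vector with $\Lambda_2^A\le1$. The same argument gives $\sum_wF_w^AC_w^B\phi_2\approx\phi_2$. Take $\xi=\sum_wF_w^AF_w^B\phi_2$. ∎

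In an error-free run, each party holds a copy of the other's view. We may therefore take all these decoders to be diagonal in the view registers, and we do so.

### 6.3 Errors Go Unnoticed at Full Speed

**Fact 13.** *If $a_w,b_w$ are Hermitian, $\sum_wa_w^2\le M$ and $\sum_wb_w^2\le M'$, then $\sum_wa_w\otimes b_w\le\sqrt M\otimes\sqrt{M'}$.*

*Proof.* By continuity, assume $M$ and $M'$ are invertible. The operator $\sum_wM^{-1/2}a_w\otimes b_wM'^{-1/2}$ is a row contraction times a column contraction, so its norm is at most $1$. It is similar to the Hermitian operator
$$(M\otimes M')^{-1/4}\Bigl(\sum_wa_w\otimes b_w\Bigr)(M\otimes M')^{-1/4},$$
whose eigenvalues are therefore at most $1$. ∎

In this subsection and the next, $\phi$ is $0$-fresh and runs at full speed. Let $F^A,F^B$ be fresh projectors at the root that fix $\phi$.

Fix an even $r$ with $2\le r\le2k$. For $v\in\Sigma^r$, let $A_v$ be $q^{r/4}$ times the product of Alice's operators on view $v$, multiplied on the right by $F^A$. Define $B_v$ likewise. The state after $r$ rounds with errors $e\in\Sigma^r$ is
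$$\phi_r^e=q^{-r/2}\sum_v|v\rangle_A|v+e\rangle_B\,(A_v\otimes B_{v+e})\phi .$$
Put $M_v^A=A_v^\dagger A_v$ and $M_v^B=B_v^\dagger B_v$. Choose $v$ uniformly, and let $\mathsf a,\mathsf b$ be the outcomes of measuring the observables $M_v^A$ and $M_{v+e}^B$ on $\phi$. Completeness of the instruments gives, for every $e$,
$$\mathbb E\,\mathsf a=\mathbb E\,\mathsf b=\mathbb E\,\mathsf{ab}=1.\tag{3}$$

Let $g(x)=x^{-1/2}$ on $[1/2,2]$, and $g(x)=0$ elsewhere. The operators $V_v=B_v\,g(M_v^B)$ are partial isometries, so
$$W_e=\sum_v|v+e\rangle\langle v|\otimes V_{v+e}V_v^\dagger$$
is a contraction on Bob's side. We show that it reproduces the effect of the errors.

**Lemma 14.** *Uniformly in $e$, the variables $\mathsf a$, $\mathsf b$ and $\mathsf{ab}$ tend to $1$ in $L^1$, and $W_e\phi_r\approx\phi_r^e$.*

*Proof.* Let $(D_u)$ be Alice's decoder for level $r$ in $\phi_r$. Let $(D'_w)$ be Bob's decoder for level $r+1$ in $\phi_{r+1}$. By Lemmas 10 and 4, Alice has fresh projectors $F_u$ at level $r$ with $F_uC_u\phi_r\approx C_u\phi_r$. Hence $F_u\sqrt{D_u}\phi_r\approx C_u\phi_r$.

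Let $K_c$ be Alice's operators in round $r+1$, and let $\mathcal V$ be the error-free isometry of that round. Write $\hat A_v=|v\rangle\otimes A_v$ and $\hat B_{vc}=|vc\rangle\otimes B_v$. For $w\in\Sigma^{r+1}$ with parent $u$, define the positive operators
$$a_{vc,w}=q\,\hat A_v^\dagger\sqrt{D_u}F_uK_c^\dagger C_w^AK_cF_u\sqrt{D_u}\hat A_v,\qquad b_{vc,w}=\hat B_{vc}^\dagger D'_w\hat B_{vc}.$$
Legality and freshness give
$$qF_uK_c^\dagger C_w^AK_cF_u\le F_u,\qquad A_v^\dagger C_u^AA_v\le F^A,\qquad B_v^\dagger C_w^BB_v\le F^B.$$
Since $D_u\le C_u^A$ and $D'_w\le C_w^B$, we get $a_{vc,w}\le I$ and $b_{vc,w}\le I$. Also,
$$\mathbb E_c\sum_wa_{vc,w}\le M_v^A,\qquad\sum_wb_{vc,w}\le M_v^B.$$
The decoders succeed, so
$$\mathbb E_{v,c}\sum_w\langle a_{vc,w}\otimes b_{vc,w}\rangle_\phi=\sum_w\bigl\|C_w^A\sqrt{D'_w}\,\mathcal VF_u\sqrt{D_u}\phi_r\bigr\|^2=1-o(1).$$
Fact 13 and operator concavity of the square root now give $\mathbb E\sqrt{\mathsf{ab}}\ge1-o(1)$ when $e=0$.

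Together with (3), this shows that $\sqrt{\mathsf a}-\sqrt{\mathsf b}$ and $\sqrt{\mathsf{ab}}-1$ tend to $0$ in $L^2$. So $\mathsf a$ and $\mathsf b$ tend to $1$ in probability. Their individual distributions do not depend on $e$. Hence, for every $e$, all three variables tend to $1$ in probability. They are nonnegative with mean $1$, so they also converge in $L^1$.

For the last assertion, let $\zeta=q^{-r/2}\sum_v|v\rangle|v+e\rangle(A_v\otimes V_{v+e})\phi$. Then
$$\|\phi_r^e-\zeta\|^2=\mathbb E\,\mathsf{ab}\,(1-g(\mathsf b))^2=o(1).$$
Since $V_v^\dagger B_v=M_v^Bg(M_v^B)$, we also have $\|W_e\phi_r-\zeta\|^2\le\mathbb E\,\mathsf a\,(\mathsf b g(\mathsf b)-1)^2=o(1)$, where this last mean is taken with $e=0$. ∎

Errors also do not make Alice revise her opinion about the path.

**Lemma 15.** *Let $j<r$ be even. Let $(D_u)$ and $(E_u)$ be Alice's decoders for level $j$ in $\phi_j$ and $\phi_r$, respectively. Let $\mathcal U_e$ denote rounds $j+1,\dots,r$. Then, uniformly in $e$,*
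$$E_u\phi_r^e\approx\mathcal U_eD_u\phi_j^e .$$

*Proof.* Both families have total squared norm at most $1$. Let $I(e)$ be their inner product, summed over $u$. For $e=0$ both families are close to $C_u\phi_r$, so $I(0)=1-o(1)$. It suffices to show that $I(e)$ is independent of $e$ up to $o(1)$.

Put $\alpha_v=\sum_u|u\rangle E_u\hat A_v\phi$. Define $\alpha'_v$ in the same way, but insert $D_u$ after round $j$ instead of applying $E_u$ at the end. These vectors do not depend on $e$. With $M=M_{v+e}^B$, we have
$$I(e)=\mathbb E_v\langle\alpha_v,M\alpha'_v\rangle,\qquad\mathbb E_v\|\alpha'_v\|^2\le1,\qquad\mathbb E_v\|\sqrt M\alpha'_v\|^2\le1 .$$
Let $P$ be the spectral projector of $M$ for $[1/2,2]$. Then
$$\langle\alpha_v,M\alpha'_v\rangle-\langle\alpha_v,\alpha'_v\rangle=\langle(MP-I)\alpha_v,\alpha'_v\rangle+\langle\sqrt M(I-P)\alpha_v,\sqrt M\alpha'_v\rangle .$$
The vector $\alpha_v$ is obtained from $\hat A_v\phi$ by a contraction of Alice. So $\mathbb E_v\|\varphi(M)\alpha_v\|^2\le\mathbb E\,\mathsf a\,\varphi(\mathsf b)^2$ for every real function $\varphi$. By Lemma 14 and Cauchy–Schwarz, both terms on the right have mean $o(1)$. Thus $I(e)=\mathbb E_v\langle\alpha_v,\alpha'_v\rangle+o(1)$. ∎

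### 6.4 An Error Creates a Fork

Now let round $k$, which is Bob's, receive an error $e\in\Sigma$, and let all other errors be zero. We write $\phi_r^e$ and $W_e$ for this error pattern.

For $h\ge1$, we measure Alice's leak about the branches that leave the true path at level $h$ by
$$\Gamma_h(\theta)=\sum_{p\in\Sigma^h}\Lambda\Bigl(C_p\theta;\ \bigcup_{p'}X_{p'}\Bigr),$$
where $p'$ ranges over the $q-1$ siblings of $p$. By Lemma 3, $\Gamma_h\le\Lambda_{h-1}^A$. A round of Alice multiplies $\Gamma_h$ by at most $q$, and a round of Bob does not increase it.

The next lemma approximates $\phi_r^e$ by a vector with exact leak bounds. We need exact bounds because we will add many such vectors.

**Lemma 16.** *Let $r\in\{k+6,2k\}$. There are vectors $\chi^e$ with $\|\chi^e\|\le2$ and $\mathbb E_e\|\chi^e-\phi_r^e\|^2=o(1)$, each of which satisfies:*

(a) *$\Lambda_k^A(\chi^e)\le q$ and $\Lambda_0^B(\chi^e)\le q^N$;*

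(b) *$\Gamma_h(\chi^e)\le q$ for every $h\ge1$ with $h\ne k$;*

(c) *$|\langle\chi^e,\theta\rangle|^2\le q^{1-(r-k)/2}\,\Gamma_k(\theta)$ for every vector $\theta$.*

*Proof.* Let $(D'_w)$ be Bob's decoder for level $r-1$ in $\phi_r$. Define
$$G_w=W_eD'_wW_e^\dagger,\qquad H_u=\sum_{w\succeq u}C_w^AG_w .$$
The operator $H_u$ tests whether the path Alice believes in passes through $u$. For $p\in\Sigma^k$, let $\tilde H_p$ be the sum of $H_{p'}$ over the siblings $p'$ of $p$. Put
$$\mathcal R=\sum_{u\in\Sigma^{k-2}}C_uH_u-\sum_{p\in\Sigma^k}C_pH_p=\sum_{p\in\Sigma^k}C_p\tilde H_p,\qquad\chi^e=\mathcal R\phi_r^e .$$
The two expressions for $\mathcal R$ agree because Alice owns level $k-2$. Each sum in the first expression is a contraction, since the $C_u$ are orthogonal and $\sum_uH_u^2\le I$. So $\|\chi^e\|\le2$.

*Approximation.* Let $j\in\{k-2,k\}$ and $u\in\Sigma^j$, and use the notation of Lemma 15. Since $W_e$ is a contraction, Lemma 14 also gives $W_e^\dagger\phi_r^e\approx\phi_r$. Hence
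$$H_u\phi_r^e\approx W_e\sum_{w\succeq u}C_w^AD'_w\phi_r\approx W_eC_u\phi_r\approx W_eE_u\phi_r\approx E_u\phi_r^e\approx\mathcal U_eD_u\phi_j^e .$$

For $j=k-2$, no error has occurred by time $j$, so the last family is close to $C_u\phi_r^e$. Thus $\sum_uC_uH_u\phi_r^e\approx\phi_r^e$.

For $j=k$, we get
$$\Bigl\|\sum_pC_pH_p\phi_r^e\Bigr\|^2\le\sum_p\langle D_pC_p^B\rangle_{\phi_k^e}+o(1).$$
When $e$ is uniform, Alice receives an independent uniform symbol in round $k$. So she must guess $k/2$ of Bob's labels from his $k/2-1$ earlier messages. By Lemma 3, the sum on the right has mean at most $1/q$. This proves the approximation.

*Alice's leak in (a), and (b).* We have $\Lambda_0^A(\phi_r^e)\le q^{r/2}$. For every level $h$,
$$\sum_{p\in\Sigma^h}(C_p\mathcal R)^\dagger(C_p\mathcal R)=\mathcal R^\dagger\mathcal R\le\sum_{p\in\Sigma^k}\tilde H_p\le q\sum_wC_w^AG_w,$$
and the right side has mean at most $q^{1-r/2}$. By Lemma 3(b), it remains to check which labels control $C_p\mathcal R$. Apart from labels at the proper ancestors of $p$, they lie in:

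- the subtree of $p$, if $h<k$;
- the subtrees of the siblings of the level-$k$ prefix of $p$, if $h\ge k$.

These labels avoid $X_p$ when $h=k$. They avoid the sibling subtrees of $p$ when $h\ne k$.

*Bob's leak in (a).* Expand $\chi^e$ over $p$, $w$ and Bob's view in the outer factor $W_e$. There are at most $q^{3r}$ terms. Each is $q^{r/4}$ times a product of legal contractions, applied to a vector of norm at most $2$ that is fixed by $F^B$. Lemma 3 gives $\Lambda_0^B(\chi^e)\le4q^{13r/2}\le q^N$.

*Part (c).* By Cauchy–Schwarz,
$$|\langle\chi^e,\theta\rangle|^2\le\Bigl(\sum_p\langle\tilde H_p\rangle_{\phi_r^e}\Bigr)\Bigl(\sum_p\langle\tilde H_p\rangle_{C_p\theta}\Bigr).$$
The first factor is at most $q$. On the range of $C_p^A$, each term of $\tilde H_p$ tests $(r-k)/2$ labels in a sibling subtree of $p$. By Lemma 3(b), the second factor is at most $q^{-(r-k)/2}\Gamma_k(\theta)$. ∎

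### 6.5 Splitting the State by Lag

We return to the protocol in (1). Let $\psi_t$ be its state after $t$ error-free rounds.

Let $\mathcal K_h$ be the set of vectors whose leaks at level $h$ are at most $q^{1/4}$ for the owner and $q^{2N}$ for the other party. It is closed and convex, and it contains $0$. Let $\kappa_{t,h}$ be its nearest point to $\psi_t$. This vector has norm at most $1$, so it is $h$-admissible. For all $\theta\in\mathcal K_h$,
$$\|\psi_t-\theta\|^2\ge\|\psi_t-\kappa_{t,h}\|^2+\|\kappa_{t,h}-\theta\|^2.\tag{4}$$
Equivalently, $\operatorname{Re}\langle\psi_t-\kappa_{t,h},\,\theta-\kappa_{t,h}\rangle\le0$. If $\xi$ is $h$-slow, then $q^{1/8}\xi\in\mathcal K_h$. Hence
$$s_h(\psi_t-\kappa_{t,h})\le q^{-1/8}.\tag{5}$$

For $k\le t<N$ and $0\le\ell\le\Delta+3$, define the *component of lag $\ell$* by
$$\psi_{t,\ell}=\kappa_{t,t-\ell}-\kappa_{t,t-\ell-1}.$$

**Claim 17.**

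(a) *$\psi_{t,\ell}\perp\xi$ for every $h$-slow $\xi$ with $h<t-\ell$. Also, $\psi_{t,\ell}\perp\psi_{t,\ell'}$ when $|\ell-\ell'|\ge2$.*

(b) *$\sum_\ell\|\psi_{t,\ell}\|^2\le1+o(1)$ and $\sum_\ell\psi_{t,\ell}\approx\psi_t$.*

*Proof.* By Lemma 10 with $r=0$, an $h$-admissible vector is negligibly close to a slow vector at each larger level. Part (a) follows from this and (5).

For (b), apply (4) with $\theta\doteq\kappa_{t,h-1}$. Summing over $h$ telescopes and gives the first assertion.

The sum of the components is $\kappa_{t,t}-\kappa$, where $\kappa=\kappa_{t,t-\Delta-4}$. Lemma 10 gives $\kappa_{t,t}\doteq\psi_t$. By Lemma 10 and Corollary 6, the remaining rounds take $\kappa$ negligibly close to an $(N-\Delta)$-fresh vector. Using (4) with $\theta=0$, and then (1),
$$\|\kappa\|^2\le\operatorname{Re}\langle\psi_t,\kappa\rangle\le f_{N-\Delta}(\psi_N)+o(1)=o(1).\qquad∎$$

**Claim 18.** *There is a time $\tau\in[k,N-4k]$ with the following properties.*

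(a) *For $\tau<t\le\tau+3k$, the error-free evolution from $\tau$ to $t$ satisfies $\mathcal U\psi_{\tau,\ell}\approx\psi_{t,\ell}$, as families indexed by $\ell$.*

(b) *Let $t^*=\tau+2+k$, and let $\psi_t^e$ be the state when the only error is $e\in\Sigma$, in round $t^*$. Then $\mathbb E_ef_{N-\Delta}(\psi_N^e)^2=o(1)$.*

*Proof.* Put $\delta_t=\sum_{\ell=0}^{\Delta+4}\|\psi_t-\kappa_{t,t-\ell}\|^2$, which lies in $[0,\Delta+5]$. For $t<t'$, Lemma 10 and (4) give
$$\sum_{\ell=0}^{\Delta+4}\|\mathcal U\kappa_{t,t-\ell}-\kappa_{t',t'-\ell}\|^2\le\delta_t-\delta_{t'}+\text{negligible}.$$
So $\delta_t$ is nonincreasing up to negligible terms, and (a) holds whenever $\delta_\tau-\delta_{\tau+3k}=o(1)$.

For uniform $\tau$, this difference has mean $O(k\Delta/N)=o(1)$. The quantity in (b) also has mean $o(1)$, by (1). Hence some $\tau$ satisfies both. ∎

Renaming the parties if necessary, let Alice be the speaker of round $\tau+1$. Call $\ell$ *aligned* if the speaker of round $\tau+i$ owns level $\tau-\ell+i-1$ for all $1\le i\le3k$.

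If $\ell$ is not aligned, Lemma 10 and Claim 17(a) give $\mathcal U\psi_{\tau,\ell}\perp\psi_{\tau+3k,\ell}$. By Claim 18(a), such components have total squared norm $o(1)$. For these lags, we set all the approximating vectors constructed below to zero.

We next split the aligned components into pieces that run at full speed. For any vector $\theta$ and levels $j\le h$,
$$\sum_{u\in\Sigma^j}\|C_u\theta\|\,s_h(C_u\theta)\le\|\theta\|\,s_h(\theta).\tag{6}$$
Indeed, if $\xi_u$ is $h$-slow and lies in the range of $C_u$, then $\sum_u\|C_u\theta\|\,\xi_u/\|\theta\|$ is $h$-slow.

By Lemma 10, after a negligible change, $\psi_{\tau,\ell}$ has leaks $O(q^{1/4})$ and $O(q^{2N})$ at level $\tau-\ell$. Split it by the projectors $C_u$ of that level, and regard each normalized piece as an instance rooted at $u$. By Markov's inequality, the pieces that are not admissible have negligible total squared norm.

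Claims 17(a) and 18(a) give $\sum_\ell s_{\tau+3k-\ell-1}(\mathcal U\psi_{\tau,\ell})^2=o(1)$ at time $\tau+3k$. Combine this with (6), Claim 17(b), Cauchy–Schwarz and Markov's inequality. After discarding total squared norm $o(1)$, every remaining piece runs at full speed, with a common $o(1)$.

Apply Lemma 12(b) to each piece and add the results. We obtain $(\tau+2-\ell)$-fresh vectors $\phi^{(\ell)}\approx\psi_{\tau+2,\ell}$. Split these at level $\tau+2-\ell$ and discard pieces in the same way. Each remaining piece is now $0$-fresh in its own instance and runs at full speed, with $R=3k-2$. Its $k$-th round is round $t^*$.

### 6.6 Putting the Components Together

Apply Lemma 16 to each remaining normalized piece. Add the resulting vectors within each lag, weighted by the norms of the pieces. Call the sums $\chi_\ell$ for $r=k+6$, and $\chi'_\ell$ for $r=2k$. They live at times $t^*+6$ and $t^*+k$, and they fork at level
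$$h_\ell=t^*-\ell,$$
which Alice owns when $\ell$ is aligned.

Let $\mathcal U_1$ denote the seven rounds $t^*,\dots,t^*+6$, including the error. Let $\mathcal U_2$ denote the next $k-6$ rounds. Put $\theta_\ell=\mathcal U_1\psi_{t^*-1,\ell}$. By Claims 17 and 18 and Lemma 16, we can fix one $e$ for which
$$f_{N-\Delta}(\psi_N^e)=o(1),\qquad\sum_\ell\theta_\ell\approx\psi_{t^*+6}^e,\qquad\chi_\ell\approx\theta_\ell,\qquad\chi'_\ell\approx\mathcal U_2\chi_\ell.\tag{7}$$

Since $\Delta=o(k)$, every level $h_{\ell'}$ exceeds the root level of every piece. Summing the bounds of Lemma 16 over the pieces gives, for $\chi\in\{\chi_\ell,\chi'_\ell\}$ and $\ell'\ne\ell$,
$$\Lambda_{h_\ell}^A(\chi)=O(q),\qquad\Lambda_{h_\ell}^B(\chi)=O(q^N),\qquad\Gamma_{h_{\ell'}}(\chi)=O(q).\tag{8}$$
By Cauchy–Schwarz, it also gives, for every $\theta$,
$$|\langle\chi_\ell,\theta\rangle|^2=O(q^{-2})\,\Gamma_{h_\ell}(\theta),\qquad|\langle\chi'_\ell,\theta\rangle|^2=O(q^{1-k/2})\,\Gamma_{h_\ell}(\theta).\tag{9}$$

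It remains to pass from the families in (7) to their sums.

**Claim 19.** *$\sum_\ell\chi_\ell\approx\psi_{t^*+6}^e$.*

*Proof.* We show that $(\chi_\ell-\theta_\ell)\perp(\chi_{\ell'}-\theta_{\ell'})$ whenever $|\ell-\ell'|\ge40$. Then
$$\Bigl\|\sum_\ell(\chi_\ell-\theta_\ell)\Bigr\|^2\le80\sum_\ell\|\chi_\ell-\theta_\ell\|^2+o(1)=o(1).$$

Claim 17(a) gives $\theta_\ell\perp\theta_{\ell'}$. Equations (8) and (9) give $\chi_\ell\perp\chi_{\ell'}$. To prove $\chi_\ell\perp\theta_{\ell'}$, we may assume $\ell$ is aligned. There are two cases.

*Case 1: $\ell'\ge\ell+40$.* By Lemma 10, $\theta_{\ell'}$ is negligibly close to a difference of two $(h_\ell-2)$-slow vectors. Alice owns that level, so each of them has $\Gamma_{h_\ell}\le\Lambda_{h_\ell-2}^A\le1$. Now apply (9).

*Case 2: $\ell'\le\ell-40$.* The operator $\mathcal U_1^\dagger$ is a sum of $q^7$ products of legal contractions, so it multiplies leaks by at most $q^{14}$. By (8) and Corollary 6, $\mathcal U_1^\dagger\chi_\ell$ is negligibly close to an $(h_\ell+36)$-fresh vector. Since $h_\ell+36<t^*-1-\ell'$, Claim 17(a) gives $\mathcal U_1^\dagger\chi_\ell\perp\psi_{t^*-1,\ell'}$. ∎

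**Claim 20.** *$\sum_\ell\chi'_\ell\approx\psi_{t^*+k}^e$.*

*Proof.* Let $\ell\ne\ell'$. Equations (8) and (9) give $\chi'_\ell\perp\chi'_{\ell'}$ and $\mathcal U_2\chi_\ell\perp\mathcal U_2\chi_{\ell'}$.

Alice speaks $k/2-3$ times in $\mathcal U_2$. So (8) gives $\Gamma_{h_\ell}(\mathcal U_2\chi_{\ell'})=O(q^{k/2-2})$, and (9) gives
$$|\langle\chi'_\ell,\mathcal U_2\chi_{\ell'}\rangle|^2=O(q^{-1}).$$
Thus the differences $\chi'_\ell-\mathcal U_2\chi_\ell$ have negligible pairwise inner products. By (7), their sum has norm $o(1)$. Claim 19 finishes the proof. ∎

By (8) and Corollary 6, each $\chi'_\ell$ is negligibly close to a $(t^*+8)$-fresh vector. Run the remaining $N-t^*-k$ rounds. By Lemma 10 and Corollary 6, each of these vectors ends negligibly close to an $(N-k+12)$-fresh vector of norm $O(1)$.

The sum of these $\Delta+4$ fresh vectors is within $o(1)$ of $\psi_N^e$, by Claim 20. By Lemma 3(a), both of its leaks at level $N-k+12$ are $O(\Delta^2)\le q$. One more use of Corollary 6 shows that $\psi_N^e$ is within $o(1)$ of an $(N-k+18)$-fresh vector.

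Since $\Delta=o(k)$, we conclude that $f_{N-\Delta}(\psi_N^e)=1-o(1)$. This contradicts (7) and proves Lemma 7. ∎

## References

[BK02] H. Barnum and E. Knill. Reversing quantum dynamics with near-optimal quantum and classical fidelity. *J. Math. Phys.* 43, 2002. arXiv:quant-ph/0004088.

[BNTTU14] G. Brassard, A. Nayak, A. Tapp, D. Touchette and F. Unger. Noisy interactive quantum communication. *FOCS*, 2014. arXiv:1309.2643.

[EKPS23] K. Efremenko, G. Kol, D. Paramonov and R. R. Saxena. The rate of interactive codes is bounded away from 1. *STOC*, 2023.

[GH15] R. Gelles and B. Haeupler. Capacity of interactive communication over erasure channels and channels with feedback. *SODA*, 2015.

[Hae14] B. Haeupler. Interactive channel capacity revisited. *FOCS*, 2014. arXiv:1408.1467.

[JRS03] R. Jain, J. Radhakrishnan and P. Sen. A lower bound for the bounded round quantum communication complexity of set disjointness. *FOCS*, 2003.

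[KNTZ07] H. Klauck, A. Nayak, A. Ta-Shma and D. Zuckerman. Interaction in quantum communication. *IEEE Trans. Inf. Theory* 53, 2007. arXiv:quant-ph/0603135.

[KR13] G. Kol and R. Raz. Interactive channel capacity. *STOC*, 2013.

[KWHZK95] P. Kwiat, H. Weinfurter, T. Herzog, A. Zeilinger and M. A. Kasevich. Interaction-free measurement. *Phys. Rev. Lett.* 74, 1995.

[LNSTYY18] D. Leung, A. Nayak, A. Shayeghi, D. Touchette, P. Yao and N. Yu. Capacity approaching coding for low noise interactive quantum communication. *STOC*, 2018.

[LNSTYY21] D. Leung, A. Nayak, A. Shayeghi, D. Touchette, P. Yao and N. Yu. Capacity approaching coding for low noise interactive quantum communication, Part I: Large alphabets. *IEEE Trans. Inf. Theory* 67(8):5443–5490, 2021. arXiv:2001.02818.

[NS02] A. Nayak and J. Salzman. On communication over an entanglement-assisted quantum channel. *STOC*, 2002. arXiv:quant-ph/0206122.

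[Sch92] L. J. Schulman. Communication on noisy channels: A coding theorem for computation. *FOCS*, 1992.

[Sch96] L. J. Schulman. Coding for interactive communication. *IEEE Trans. Inf. Theory* 42, 1996.

[Wat18] J. Watrous. *The Theory of Quantum Information*. Cambridge University Press, 2018.
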